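\documentclass[12pt,leqno,fleqn]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb,mathrsfs,hyperref}

\newtheoremstyle{ital}{}{}{\itshape}{}{}{}{ }{\textup{(#2)}\thmname{ \textbf{#1}}\thmnote{ \textup{(#3)}}}
\newtheoremstyle{upri}{}{}{\upshape}{}{}{}{ }{(#2)\thmname{ \textbf{#1}}}
\numberwithin{equation}{section}
\theoremstyle{ital}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{note}[equation]{}
\theoremstyle{upri}
\newtheorem{conv}[equation]{}
\newtheorem{rem}[equation]{Remark}
\newtheorem{exam}[equation]{Example}

\newcommand{\gauss}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\hgt}{\operatorname{ht}}
\newcommand{\sfin}{\sum\nolimits_{\mathrm{fin}}}
\newcommand{\sinf}{\sum\nolimits_{\mathrm{inf}}}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\title{Convexity of descendents and classical parameters in $Q$-polynomial distance-regular graphs of large diameter}
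\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A \emph{descendent} of a $Q$-polynomial distance-regular graph with diameter $d$ is a vertex subset whose width $w$ and dual width $w^*$ add up to $d$.
Tanaka proved that a descendent with $1<w<d$ is convex if and only if the graph has classical parameters.
We show that both conditions hold automatically when $d\ge 183$, apart from one family of disconnected subsets of hypercubes.
This is deduced from a general theorem: a $Q$-polynomial distance-regular graph with $d\ge183$ has classical parameters, or else is a polygon, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph.
For all $d\ge4$, we also remove the hypothesis of classical parameters from Tanaka's characterization of the five families associated with regular quantum matroids.
\end{abstract}

\section{Introduction}

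The classification of $Q$-\emph{polynomial distance-regular graphs} with large diameter, proposed by Bannai and Ito \cite{BI}, is a central problem of algebraic combinatorics; see \cite{BCN,DKT} for background.
Except for the polygons, every known family with unbounded diameter has \emph{classical parameters} or is derived from a family which has.
This includes the families recently found in \cite{QXGK}; see also the account in \cite{GV}.

Brouwer, Godsil, Koolen and Martin \cite{BGKM} attached to each vertex subset $Y$ of such a graph $\Gamma$ a \emph{width} $w$ and a \emph{dual width} $w^*$, and proved that $w+w^*$ is at least the diameter $d$.
Tanaka \cite{T} called $Y$ a \emph{descendent} when equality holds.
His main theorem \cite[(6.3)]{T} states that a descendent with $1<w<d$ is convex if and only if $\Gamma$ has classical parameters.
It does not say whether nonconvex descendents occur.
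In this paper we find all of them for $d\ge183$, and we do so by determining all $Q$-polynomial distance-regular graphs with $d\ge183$ which lack classical parameters.

Leonard's theorem \cite{Leonard}, \cite[\S3.5]{BI} divides the parameters of $\Gamma$ into seven cases.
Cases IA, IIA, IIC give classical parameters, as does Case I when its parameter $s^*$ vanishes.
Cases II, IIB, III were settled for large $d$ by Terwilliger \cite{TII,TIIB,TIII}, with some uniqueness questions resolved later; see \cite{GK}.
There remains the generic case, namely Case I with $s^*\ne0$.
As far as we know, it has been treated for large $d$ only under additional hypotheses.
The closest results are those of Caughman \cite{Caughman} and Miklavi\v{c} \cite{Miklavic} on bipartite graphs ($d\ge12$ and $d\ge9$, respectively), of Lang and Terwilliger \cite{LT} on almost bipartite graphs, and of Dickie and Terwilliger \cite{DT} on dual bipartite graphs.
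Their diameter bounds are much smaller than ours.

We proceed as follows.
\S\ref{sec: prelim} states the results which we quote, and \S\ref{sec: heights} contains elementary estimates for heights of algebraic numbers.
In \S\ref{sec: generic} we prove that Case I with $s^*\ne0$ forces $d\le182$ unless $\Gamma$ is a polygon (Theorem \eqref{generic}).
In that case $c_i$ is the value at $q^i$ of a rational function with a finite nonzero pole.
The integrality of the intersection numbers $p^{i+j}_{ij}$ bounds the height of this function from above, while the integrality of the $c_i$ forces its residue to be highly divisible.
For large $d$ these two facts contradict the product formula.
The integrality of $p^{i+j}_{ij}$ has been used before by Koolen and his coauthors \cite{KGLY,KLPY} to bound $c_2$ for graphs with classical parameters.

\S\ref{sec: convexity} draws the consequences.
For $d\ge183$ we list the graphs and $Q$-polynomial orderings which do not come from classical parameters (Theorem \eqref{classification}).
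We then show that a descendent with $1<w<d$ is always convex, with one explicit family of exceptions in the $d$-cube (Theorem \eqref{convexity}).
Both statements fail for $d=5$, and we do not settle the range $6\le d\le182$.

\S\ref{sec: matroids} is independent of \S\S\ref{sec: heights}--\ref{sec: convexity}.
Tanaka \cite[(7.19)]{T} characterized the Johnson, Hamming, Grassmann, bilinear forms and dual polar graphs with $d\ge4$ by classical parameters together with two conditions on a family of descendents.
He suggested \cite[(7.21)]{T} that the first hypothesis is redundant when the family consists of all descendents.
We prove that it is redundant for every such family (Theorem \eqref{semilattice}), and that $d\ge4$ is needed for this.

\section{$Q$-polynomial distance-regular graphs and descendents}\label{sec: prelim}

We use the standard notation of \cite{BCN,T}.

\begin{conv}
Throughout, $\Gamma$ is a distance-regular graph with vertex set $X$, distance $\partial$, diameter $d\ge3$ and distance matrices $A_0,\dots,A_d$, and $\{E_i\}_{i=0}^d$ is a fixed $Q$-polynomial ordering of its primitive idempotents.
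\end{conv}

The dual eigenvalues, defined by $|X|E_1=\sum_i\theta_i^*A_i$, are mutually distinct.
Write $V_j=(E_0+\dots+E_j)\mathbb{C}^X$.
The entrywise product of a vector in $V_1$ and a vector in $V_j$ lies in $V_{j+1}$.
The intersection numbers satisfy $c_0=0$, $1=c_1\le c_2\le\dots\le c_d$, and counting geodesics gives
\begin{equation}\label{divisibility}
	\frac{c_{l+1}c_{l+2}\cdots c_{l+j}}{c_1c_2\cdots c_j}=p^{l+j}_{lj}\in\mathbb{Z}\quad(l+j\le d).
\end{equation}

We name the seven cases of Leonard's theorem, and their parameters, as in \cite[(A.1)]{T}.
In all of them, $(\theta^*_{i-1}-\theta^*_{i+2})/(\theta^*_i-\theta^*_{i+1})$ is independent of $i$ $(1\le i\le d-2)$.
Call the ordering $\{E_i\}_{i=0}^d$ \emph{classical} if $\Gamma$ has classical parameters for which it is the standard ordering.
By \cite[Theorem 8.4.1]{BCN} and \cite[(6.2)]{T}, the following are equivalent: the ordering is classical; the differences $\theta_i^*-\theta_{i+1}^*$ form a geometric progression; we are in Case I with $s^*=0$ or in one of Cases IA, IIA, IIC.

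In Case I with $s^*\ne0$ there are complex numbers $q,h,h^*,r_1,r_2$ with $qhh^*\ne0$ such that
\begin{gather}
	\theta_i^*-\theta_j^*=h^*(q^{-i}-q^{-j})(1-s^*q^{i+j+1})\quad(0\le i,j\le d),\label{dual eigenvalues}\\
	c_i=\frac{h(1-q^i)(1-s^*q^{i+d+1})(r_1-s^*q^i)(r_2-s^*q^i)}{s^*q^d(1-s^*q^{2i})(1-s^*q^{2i+1})}\quad(1\le i\le d-1);\label{ci}
\end{gather}
see \cite[\S3.5]{BI} or \cite[(3.10), (A.1)]{T}.

\begin{thm}[{\cite[Theorem III.7.11]{BI}; see also \cite{Dickie}}]\label{integral}
If $d\ge34$ and $\Gamma$ is not a polygon, then the eigenvalues of $\Gamma$ are integers.
Consequently the $\theta_i^*$ are rational.
\end{thm}

The next theorem combines Terwilliger's classifications \cite{TII,TIIB,TIII}, the characterization of the folded graphs by their intersection arrays (see \cite{GK} and the references there), and the determination of the graphs with two $Q$-polynomial orderings \cite{Dickie}.
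A bar denotes a folded graph.

\begin{thm}\label{known cases}
Suppose $d\ge14$ and Case II, IIB or III holds.
Then $\Gamma$ appears in the following table, and $\theta_i^*$ is an affine function of the corresponding $\vartheta_i$.
\end{thm}
\begin{center}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{cllll}
\hline
 & $\Gamma$ & Case & $\vartheta_i$ & $s^*$\\
\hline
(a) & $\bar J(2t,t)$, $\frac12\bar H(2t,2)$, $\bar H(t,2)$ & II, IIB & $i(i-t)$ & $-t-1$\\
 & \quad where $t\in\{2d,2d+1\}$ & & &\\
(b) & $\frac12H(2d+1,2)$ & II & $i(i-d-\frac12)$ & $-d-\frac32$\\
(c) & Odd graph $O_{d+1}$, $\bar H(2d+1,2)$ & III & $(-1)^i(2d+1-2i)$ & $2d+2$\\
(d) & $H(d,2)$, $d$ even & III & $(-1)^i(d-2i)$ & $d+1$\\
\hline
\end{tabular}
\end{center}

Let $Y\subseteq X$ be nonempty, with characteristic vector $\hat Y$ and induced subgraph $\Gamma_Y$.
Its \emph{width} $w=w(Y)$ is the largest distance in $\Gamma$ between two of its vertices, and its \emph{dual width} $w^*$ is the least $j$ with $\hat Y\in V_j$.
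We have $w+w^*\ge d$ by \cite{BGKM}, and $Y$ is a \emph{descendent} if $w+w^*=d$.
It is \emph{convex} if it contains every geodesic between two of its vertices.

Let $k_i$ be the valency of $A_i$.
As observed in \cite{BGKM}, $\hat Y^{\mathsf T}A_i\hat Y/k_i$ is a polynomial of degree $w^*$ in $\theta_i^*$, and it vanishes for $i>w$.
Hence a descendent satisfies
\begin{equation}\label{inner}
	\frac{\hat Y^{\mathsf T}A_i\hat Y}{|Y|\,k_i}=\prod_{l=w+1}^d\frac{\theta_i^*-\theta_l^*}{\theta_0^*-\theta_l^*}\quad(0\le i\le d).
\end{equation}
In particular, each of the distances $0,1,\dots,w$ occurs in $Y$.

\begin{thm}[{\cite[(4.2), (6.3) and its proof, (6.4)]{T}}]\label{Tanaka}
Let $Y$ be a descendent with $1<w<d$.
\begin{enumerate}
\item[\textup{(i)}] $Y$ is convex if and only if the ordering is classical. In this case, if $\Gamma$ has classical parameters $(d,q,\alpha,\beta)$ then $\Gamma_Y$ has classical parameters $(w,q,\alpha,\beta)$.
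\item[\textup{(ii)}] Unless Case III holds with $w^*$ odd, $\Gamma_Y$ is distance-regular with diameter $w$, and
\[
	\frac{c_2(\Gamma_Y)}{c_2}=
	\begin{cases}
	\dfrac{(s^*+d+2)(s^*+w+3)}{(s^*+w+2)(s^*+d+3)} & \text{in Cases II, IIB},\\[2ex]
	(s^*-d-2)/(s^*-w-2) & \text{in Case III with $d,w$ even},\\
	(s^*-w-3)/(s^*-d-3) & \text{in Case III with $d,w$ odd}.
	\end{cases}
\]
\end{enumerate}
\end{thm}

\section{Heights}\label{sec: heights}

Our reference for this section is \cite[Chapter 1]{BG}.
Let $K$ be a number field.
For a place $v$ of $K$, let $|\cdot|_v$ be the absolute value which extends the ordinary or a $p$-adic absolute value of $\mathbb{Q}$.
\emph{In every sum over places, the term indexed by $v$ carries the weight $[K_v:\mathbb{Q}_v]/[K:\mathbb{Q}]$.}
We write $\sfin$ and $\sinf$ for sums over the finite and the infinite places.
The weights of the infinite places add up to $1$, and the product formula reads $\sum_v\log|\xi|_v=0$ for $\xi\in K^\times$.
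Put $\epsilon_v=\log2$ if $v$ is infinite and $\epsilon_v=0$ otherwise, so that $|\xi+\zeta|_v\le e^{\epsilon_v}\max\{|\xi|_v,|\zeta|_v\}$.

The \emph{height} of $\xi\in K^\times$ is $\hgt(\xi)=\sum_v\log^+|\xi|_v$, where $\log^+=\max\{0,\log\}$.
It does not depend on $K$, and it satisfies $\hgt(\xi^n)=|n|\hgt(\xi)$ and $\hgt(\xi\zeta)\le\hgt(\xi)+\hgt(\zeta)$.

For $f\in K[u]$, let $\|f\|_v$ be the maximum (for finite $v$) or the sum (for infinite $v$) of the absolute values of the coefficients.
This norm is submultiplicative, and it is multiplicative for finite $v$ by Gauss's lemma.
Moreover $|f(\xi)|_v\le\|f\|_v\max\{1,|\xi|_v\}^{\deg f}$.

For $\xi\in K\setminus\{0,1\}$ define
\[
	\lambda_v(\xi)=\log^+|\xi|_v-\log|1-\xi|_v.
\]
Then $\lambda_v(\xi)=\lambda_v(\xi^{-1})\ge-\epsilon_v$.
If $v$ is finite and $\lambda_v(\xi)>0$, then $|\xi|_v=1$.
By the product formula,
\begin{equation}\label{lambda sums}
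	\sum\nolimits_v\lambda_v(\xi)=\hgt(\xi),\qquad \sfin\lambda_v(\xi)\le\hgt(\xi)+\log2,\qquad \sinf\lambda_v(\xi)\le\hgt(\xi).
\end{equation}

\begin{note}\label{triangle}
For distinct $\xi,\zeta\in K\setminus\{0,1\}$ we have $\min\{\lambda_v(\xi),\lambda_v(\zeta)\}\le\lambda_v(\xi/\zeta)+\epsilon_v$.
\end{note}

\begin{proof}
Inverting both $\xi$ and $\zeta$ changes neither side, so we may assume $m:=\max\{|\xi|_v,|\zeta|_v\}\ge1$.
Then
\[
	e^{-\lambda_v(\xi/\zeta)}=\frac{|\xi-\zeta|_v}{m}\le e^{\epsilon_v}\max\Bigl\{\frac{|1-\xi|_v}{m},\frac{|1-\zeta|_v}{m}\Bigr\}\le e^{\epsilon_v}\max\bigl\{e^{-\lambda_v(\xi)},e^{-\lambda_v(\zeta)}\bigr\}.\qedhere
\]
\end{proof}

Now fix $q\in K^\times$ which is not a root of unity, and put
\[
	\eta=\hgt(q),\qquad \tau_v=\bigl|\log|q|_v\bigr|,\qquad Q_v(n)=\sum_{m=1}^n\lambda_v(q^m).
\]
Then $Q_v(n)\ge0$ for finite $v$, and
\begin{equation}\label{Q sums}
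	\sum\nolimits_v\tau_v=2\eta,\qquad \sum\nolimits_vQ_v(n)=\binom{n+1}{2}\eta,\qquad \sfin Q_v(n)\le\binom{n+1}{2}\eta+n\log2.
\end{equation}

\begin{note}\label{binomial}
For $0\le i\le n$, the number $Q_v(i)+Q_v(n-i)-Q_v(n)$ is at most $0$ if $v$ is finite, and at most $\log\binom ni$ if $v$ is infinite.
\end{note}

\begin{proof}
It equals $\log\bigl|\gauss{n}{i}_q\bigr|_v-i(n-i)\log^+|q|_v$.
The $q$-binomial coefficient is a polynomial in $q$ of degree $i(n-i)$ whose coefficients are nonnegative integers with sum $\binom ni$.
\end{proof}

\begin{note}\label{interpolation}
Let $f,g\in K[u]$ be nonzero and of degree at most $n$, and let $v$ be a place.
If $|f(q^i)|_v\le B\,|g(q^i)|_v$ for $0\le i\le n$, then
\[
	\log\|f\|_v\le\log B+\log\|g\|_v+Q_v(n)+\binom n2\tau_v+2n\epsilon_v.
\]
\end{note}

\begin{proof}
We have $f=\sum_{i=0}^nf(q^i)\prod_{l\ne i}(u-q^l)/(q^i-q^l)$ and $|f(q^i)|_v\le B\|g\|_v\max\{1,|q|_v\}^{ni}$.
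For $l\ne i$,
\[
	\frac{\max\{1,|q|_v\}^i\,\|u-q^l\|_v}{|q^i-q^l|_v}
	\le\frac{e^{\epsilon_v+\lambda_v(q^{i-l})}\max\{1,|q|_v\}^{i+l}}{\max\{|q|_v^i,|q|_v^l\}}
	=e^{\epsilon_v+\lambda_v(q^{i-l})+\min\{i,l\}\tau_v}.
\]
Since $\sum_{l\ne i}\min\{i,l\}\le\binom n2$, the $i$th term of the interpolation formula has norm at most
\[
	B\|g\|_v\exp\Bigl(n\epsilon_v+Q_v(i)+Q_v(n-i)+\binom n2\tau_v\Bigr).
\]
Apply \eqref{binomial}, and take the maximum over $i$ if $v$ is finite, or the sum over $i$ if $v$ is infinite.
\end{proof}

The last estimate uses a familiar device from Erd\H{o}s's work on products of consecutive integers: at each place, set aside the largest term.

\begin{note}\label{overlap}
Let $\omega\in K^\times$, and let $\mathcal L$ be a set of $n+1$ consecutive integers such that $q^l\ne\omega$ for $l\in\mathcal L$.
Put $\Lambda_v=\max_{l\in\mathcal L}\lambda_v(q^l/\omega)$.
Then
\[
	\sum_{l\in\mathcal L}\hgt(q^l/\omega)\le\sum\nolimits_v\Lambda_v+\binom{n+1}2\eta+2n\log2.
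\]
\end{note}

\begin{proof}
Fix $v$, and let the maximum be attained at $l_0$.
By \eqref{triangle}, $\lambda_v(q^l/\omega)\le\lambda_v(q^{l-l_0})+\epsilon_v$ for $l\ne l_0$.
Hence \eqref{binomial} gives $\sum_{l\in\mathcal L}\lambda_v(q^l/\omega)\le\Lambda_v+Q_v(n)+2n\epsilon_v$.
Sum over $v$.
\end{proof}

\section{Case I with $s^*\ne0$}\label{sec: generic}

\begin{conv}\label{generic convention}
In this section we assume that $\Gamma$ is not a polygon, that $d\ge46$, and that Case I holds with $s^*\ne0$.
We write $z_m=s^*q^m$.
\end{conv}

Since the $\theta_i^*$ are distinct, \eqref{dual eigenvalues} shows that $q^i\ne1$ for $1\le i\le d$ and $z_m\ne1$ for $2\le m\le2d$.

\begin{note}\label{arithmetic}
The number $q$ is algebraic and is not a root of unity, and $\eta=\hgt(q)$ satisfies $\log2\le2\eta$.
Moreover $z_m\in\mathbb{Q}(q)$, and every conjugate of $z_m$ over $\mathbb{Q}$ is $z_m$ or $z_m^{-1}$.
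\end{note}

\begin{proof}
By \eqref{integral} and \eqref{dual eigenvalues}, the numbers
\[
	\frac{\theta_0^*-\theta_3^*}{\theta_1^*-\theta_2^*}=q+1+q^{-1},\qquad
	\kappa:=\frac{\theta_1^*-\theta_2^*}{\theta_0^*-\theta_1^*}=\frac{q^{-1}-qz_2}{1-z_2}
\]
are rational.
Thus $q$ has degree at most $2$.
A root of unity of degree at most $2$ has order at most $6<d$, so $q$ is not a root of unity.
Write $q+q^{-1}=a/b$ in lowest terms with $b>0$.
The Mahler measure of $bu^2-au+b$ is $e^{2\eta}=b\max\{|q|,|q|^{-1}\}$.
It is at least $2$, because either $b\ge2$, or $b=1$ and $|a|\ge3$.

Next, $\kappa-q^{-1}=z_2(\kappa-q)$, and $\kappa\ne q$ since $q\ne q^{-1}$.
Hence $z_m=q^{m-2}(\kappa-q^{-1})/(\kappa-q)$.
Replacing $q$ by $q^{-1}$ inverts this expression.
\end{proof}

Consider the two polynomials of degree four
\[
	N(u)=\frac{h}{s^*q^d}(1-u)(1-z_{d+1}u)(r_1-s^*u)(r_2-s^*u),\qquad D(u)=(1-z_0u^2)(1-z_1u^2).
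\]
By \eqref{ci}, and because $c_0=0$,
\begin{equation}\label{values}
	N(q^i)=c_iD(q^i)\quad(0\le i\le d-1).
\end{equation}
Interpolation shows that the coefficients of $N$ lie in $\mathbb{Q}(q)$.

\begin{note}\label{pole}
There is a root $\omega$ of $D$ such that $N(\omega)\ne0$.
\end{note}

\begin{proof}
The four roots of $D$ are distinct.
If $N$ vanished at all of them, it would be a scalar multiple of $D$, so that $D(1)=D(z_{d+1}^{-1})=0$.
The first equality gives $s^*\in\{1,q^{-1}\}$ and the second gives $s^*\in\{q^{-2d-2},q^{-2d-1}\}$.
Then $q$ would be a root of unity.
\end{proof}

Fix such an $\omega$, and apply the notation of \S\ref{sec: heights} to $K=\mathbb{Q}(q,\omega)$.
We have $\omega^{-2}=z_e$ for some $e\in\{0,1\}$.
Put
\[
	M=\max\{\hgt(z_m):2\le m\le2d\}.
\]
Each $\log^+|z_m|_v$ is a convex function of $m$, so $M=\max\{\hgt(z_2),\hgt(z_{2d})\}$.
Using $z_{2d}/z_2=q^{2d-2}$ and $z_m=z_2q^{m-2}$, we find
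\begin{equation}\label{M}
	M\ge(d-1)\eta,\qquad \hgt(z_0)\le M+2\eta,\qquad \hgt(z_1)\le M+\eta.
\end{equation}

We first bound $c_4$, which controls the size of $N$ at the infinite places.

\begin{note}\label{c4}
$\log c_4\le3M+387\eta$.
\end{note}

\begin{proof}
Put $\gamma=c_1c_2\cdots c_9$, $F(u)=\prod_{i=1}^9N(q^iu)$ and $G(u)=\prod_{i=1}^9D(q^iu)$.
Both polynomials have degree $36$.
Since $d\ge46$, \eqref{values} gives $F(q^l)=c_{l+1}\cdots c_{l+9}\,G(q^l)$ for $0\le l\le36$.
By \eqref{divisibility}, $\gamma$ divides $c_{l+1}\cdots c_{l+9}$.

Let $v$ be a finite place.
Then \eqref{interpolation} applies with $B=|\gamma|_v$ and yields
\[
	\log\frac{\|F\|_v}{\|G\|_v}\le\log|\gamma|_v+Q_v(36)+630\tau_v.
\]
On the other hand, $\|N(qu)\|_v\ge|N(q)|_v=|D(q)|_v$ because $c_1=1$.
As $D(qu)=(1-z_2u^2)(1-z_3u^2)$, it follows that
\[
	\log\frac{\|N(qu)\|_v}{\|D(qu)\|_v}\ge-\lambda_v(z_2)-\lambda_v(z_3).
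\]
The substitution $u\mapsto q^{i-1}u$ multiplies the norm of a quartic polynomial by a factor between $1$ and $|q|_v^{4(i-1)}$.
It therefore changes the left side by at most $4(i-1)\tau_v$.
Summing over $1\le i\le9$ and using Gauss's lemma, we obtain
\[
	\log\frac{\|F\|_v}{\|G\|_v}\ge-9\bigl(\lambda_v(z_2)+\lambda_v(z_3)\bigr)-144\tau_v.
\]
Hence $-\log|\gamma|_v\le9(\lambda_v(z_2)+\lambda_v(z_3))+Q_v(36)+774\tau_v$.

Now sum over the finite places.
By \eqref{lambda sums}, \eqref{Q sums} and $\log2\le2\eta$,
\[
	\log\gamma\le18(M+\log2)+(666\eta+36\log2)+1548\eta\le18M+2322\eta.
\]
Finally, $c_4^6\le c_4c_5\cdots c_9\le\gamma$.
\end{proof}

For $1\le l\le d-1$ put $y_l=q^l/\omega$.
Note that $y_l^2=z_{2l+e}\ne1$.

\begin{note}\label{proximity}
Let $\mathcal L$ be a nonempty subset of $\{1,\dots,d-1\}$ and put $\Lambda_v=\max_{l\in\mathcal L}\lambda_v(y_l)$.
Then $\sum_v\Lambda_v\le8M+438\eta$.
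\end{note}

\begin{proof}
Define $B_v$ by
\[
	\log B_v=\log\|D\|_v+\log^+|c_4|_v+Q_v(4)+6\tau_v+8\epsilon_v.
\]
We have $|c_i|_v\le\max\{1,|c_4|_v\}$ for $0\le i\le4$.
So \eqref{values} and \eqref{interpolation} give $\|N\|_v\le B_v$ for every $v$.
For finite $v$ we also have $\|D\|_v\le B_v$.
Since $\sum_v\log\|D\|_v\le\hgt(z_0)+\hgt(z_1)+2\log2$, it follows from \eqref{Q sums}, \eqref{M}, \eqref{c4} that
\[
	\sum\nolimits_v\log B_v\le(2M+3\eta)+(3M+387\eta)+22\eta+10\log2\le5M+432\eta.
\]

Put $B_v'=B_v\max\{1,|\omega|_v\}^4$, so that $|N(\omega)|_v\le B_v'$ for every $v$.
We claim that
\[
	|N(\omega)|_v\le B_v'e^{-\Lambda_v}\quad\text{if $v$ is finite}.
\]
We may assume $\Lambda_v=\lambda_v(y_l)>0$ for some $l\in\mathcal L$.
Then $|y_l|_v=1$ and $|1-y_l|_v=e^{-\Lambda_v}$.
As $q^l=\omega y_l$, we get $|f(q^l)-f(\omega)|_v\le B_v'e^{-\Lambda_v}$ for both $f=N$ and $f=D$.
Since $D(\omega)=0$ and $c_l$ is an integer, $|N(q^l)|_v\le|D(q^l)|_v\le B_v'e^{-\Lambda_v}$.
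The claim follows from the ultrametric inequality.

By \eqref{pole} we may apply the product formula to $N(\omega)$.
As $4\hgt(\omega)=2\hgt(z_e)\le2M+4\eta$, this gives
\[
	\sfin\Lambda_v\le\sum\nolimits_v\log B_v+4\hgt(\omega)\le7M+436\eta.
\]

Let $v$ be infinite.
By \eqref{arithmetic}, the value $\lambda_v(z_m)$ is the same at all infinite places.
Hence \eqref{lambda sums} gives $\lambda_v(z_m)\le\hgt(z_m)\le M$ for $2\le m\le2d$.
Therefore
\[
	\lambda_v(y_l)=\lambda_v(z_{2l+e})-\lambda_v(-y_l)\le M+\log2.
\]
Thus $\sinf\Lambda_v\le M+2\eta$, and the result follows.
\end{proof}

\begin{thm}\label{generic}
Suppose that Case I holds with $s^*\ne0$ and that $\Gamma$ is not a polygon.
Then $d\le182$.
\end{thm}

\begin{proof}
We may assume \eqref{generic convention}.
For $1\le i\le43$, put $l_i=i$ if $M=\hgt(z_2)$, and $l_i=d-i$ otherwise.
In the first case $2l_i+e$ is within $2i$ of $2$.
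In the second case it is within $2i$ of $2d$, and $M=\hgt(z_{2d})$.
Hence $2\hgt(y_{l_i})=\hgt(z_{2l_i+e})\ge M-2i\eta$.
With $\mathcal L=\{l_1,\dots,l_{43}\}$ we obtain
\[
	\sum_{l\in\mathcal L}\hgt(y_l)\ge\tfrac{43}2M-946\eta.
\]
On the other hand, \eqref{overlap} with $n=42$ and \eqref{proximity} give
\[
	\sum_{l\in\mathcal L}\hgt(y_l)\le(8M+438\eta)+903\eta+84\log2\le8M+1509\eta.
\]
Thus $27M\le4910\eta$, so that $M<182\eta$.
By \eqref{M}, $d-1<182$.
\end{proof}

\begin{rem}
The proof gives $\hgt(z_2)<182\eta$ and $\log c_4<933\eta$ whenever \eqref{generic convention} holds.
The numbers $d,q,s^*,c_2,c_3,c_4$ determine $N$, and hence the intersection array.
So by Northcott's theorem, each value of $q$ allows only finitely many intersection arrays satisfying \eqref{generic convention}.
\end{rem}

\section{Classical parameters and convexity}\label{sec: convexity}

Combining \eqref{generic} with \eqref{known cases}, we obtain:

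\begin{thm}\label{classification}
Suppose $d\ge183$.
Then the ordering $\{E_i\}_{i=0}^d$ is classical, or $\Gamma$ is a polygon, or $\Gamma$ and its ordering are as in one of the rows \textup{(a)--(d)} of \eqref{known cases}.
In particular, $\Gamma$ has classical parameters or is a polygon, an Odd graph, a folded cube, a folded halved cube or a folded Johnson graph.
\end{thm}

The last sentence holds because the graphs in rows (b) and (d) have classical parameters with respect to another ordering.
We can now strengthen \eqref{Tanaka}(i).

\begin{thm}\label{convexity}
Suppose $d\ge183$ and let $Y$ be a descendent of $\Gamma$ with $1<w<d$.
Then one of the following holds.
\begin{enumerate}
\item[\textup{(i)}] $\Gamma$ has classical parameters $(d,q,\alpha,\beta)$ with standard ordering $\{E_i\}_{i=0}^d$, $Y$ is convex, and $\Gamma_Y$ has classical parameters $(w,q,\alpha,\beta)$.
\item[\textup{(ii)}] $\Gamma=H(d,2)$ with the ordering of row \textup{(d)}, and $Y=\{x\in\mathbb{F}_2^d:\sum_{i\ne j}x_i=\varepsilon\}$ for some $j\in\{1,\dots,d\}$ and $\varepsilon\in\mathbb{F}_2$.
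\end{enumerate}
The sets in \textup{(ii)} are descendents with $w=d-1$ which induce perfect matchings.
In particular, every descendent of $\Gamma$ which induces a connected subgraph is convex.
\end{thm}

\begin{proof}
If the ordering is classical then (i) holds by \eqref{Tanaka}(i).
We go through the other possibilities in \eqref{classification}, using \eqref{Tanaka}(ii).
Whenever $\Gamma_Y$ is distance-regular, $c_2(\Gamma_Y)$ is an integer between $1$ and $c_2$.

If $\Gamma$ is a polygon, then Case III does not hold, so $\Gamma_Y$ is distance-regular with diameter $w\ge2$.
But a connected proper induced subgraph of a polygon is a path, and a path with diameter at least $2$ is not regular.

In row (a) we have
\[
	\frac{c_2(\Gamma_Y)}{c_2}=\frac{t-d-1}{t-d-2}\cdot\frac{t-w-2}{t-w-1}>1,
\]
since $0<t-d-2<t-w-2$.
In row (b) we have $c_2=6$ and $c_2(\Gamma_Y)=2-4/(2w^*-1)$, which is never a positive integer.
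Both rows are thus excluded.

In row (c), $\vartheta_0$ is the largest and $\vartheta_1$ is the smallest of the $\vartheta_i$.
For $i=1$ all $w^*$ factors in \eqref{inner} are therefore negative, so $w^*$ is even.
If $d$ is odd, then $c_2(\Gamma_Y)/c_2=(2d-w-1)/(d-1)>1$.
If $d$ is even, then $c_2(\Gamma_Y)/c_2=d/(2d-w)$ lies strictly between $\frac12$ and $1$, whereas $c_2\in\{1,2\}$.
So this row is excluded as well.

In row (d), the $\vartheta_i$ are $d,d-2,\dots,-d$ in some order, with $\vartheta_0=d$, $\vartheta_{d-1}=d-2$ and $\vartheta_2=d-4$.
If $w\le d-2$, then for $i=2$ the product in \eqref{inner} has exactly one negative factor and no zero factor, which is impossible.
Hence $w=d-1$ and $\hat Y\in V_1$.
The space $E_1\mathbb{C}^X$ is spanned by the functions $\chi_j(x)=\prod_{i\ne j}(-1)^{x_i}$.
Since $d$ is even, they change sign under the antipodal map.
As $\hat Y$ is a nonconstant function with values $0,1$, its constant part is therefore $\frac12$.
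So $2\hat Y-1=\sum_j\alpha_j\chi_j$ with real $\alpha_j$, and $\sum_j\alpha_j(-1)^{x_j}=\pm1$ for all $x$.
Taking the maximum and the mean square over $x$, we find $\sum_j|\alpha_j|=\sum_j\alpha_j^2=1$.
Thus exactly one $\alpha_j$ is nonzero, and (ii) holds.

Conversely, each set in (ii) has dual width $1$ and contains no antipodal pair, so it is a descendent.
Its only edges are those in direction $j$.
The last assertion follows, since cliques and $X$ are convex.
\end{proof}

Some lower bound on $d$ is necessary.

\begin{exam}\label{HS}
The Higman--Sims graph is strongly regular with parameters $(100,22,0,6)$, and its vertex set splits into two parts $S,T$ which induce Hoffman--Singleton graphs \cite[\S13.1]{BCN}.
Let $\Gamma$ be its bipartite double, with vertices $x^+,x^-$.
This graph has diameter $5$, and it is $Q$-polynomial for the ordering $22,8,2,-2,-8,-22$ of its eigenvalues; cf.~\cite{DT}.

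Put $Y=S^+\cup T^-$.
A vertex has $15$ neighbors in $Y$ if it belongs to $Y$, and $7$ otherwise.
Hence $\hat Y\in V_1$.
The pairs at distance $5$ are the pairs $x^+,x^-$, and $Y$ contains none of them.
So $Y$ is a descendent with $w=4$.
Two nonadjacent vertices of $S$ have five common neighbors in $T$ and one in $S$.
It follows that $\Gamma_Y$ is connected and that $Y$ is not convex.
\end{exam}

We know of no counterexample to \eqref{classification} or \eqref{convexity} with $d\ge6$.
The constant $183$ is an artifact of the estimates in \S\ref{sec: generic}, and it is natural to ask whether it can be replaced by $6$.

\section{Descendents and the five families of semilattice type}\label{sec: matroids}

Following \cite[\S7]{T}, a family $\mathscr P$ of descendents satisfies (UD)$_i$ if each pair of vertices at distance $i$ lies in exactly one member of $\mathscr P$ of width $i$.
Using Terwilliger's classification of regular quantum matroids \cite{TQM}, Tanaka proved:

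\begin{thm}[{\cite[(7.19)]{T}}]\label{Tanaka semilattice}
Suppose that $d\ge4$ and that the ordering is classical.
Suppose $\mathscr P$ satisfies \textup{(UD)}$_i$ for all $i$ and is closed under nonempty intersections.
Then $\Gamma$ is a Johnson, Hamming, Grassmann, bilinear forms or dual polar graph.
\end{thm}

We shall work with weaker hypotheses.

\begin{conv}\label{family}
$\mathscr P$ is a family of descendents which satisfies (UD)$_i$ for all $i$.
Whenever the intersection of two members of $\mathscr P$ is a descendent, it belongs to $\mathscr P$.
\end{conv}

The second condition is automatic if $\mathscr P$ is the set of all descendents.
We assume \eqref{family} up to \eqref{semilattice}.
The arguments below are modelled on \cite[\S7]{T}, but avoid the use of convexity.

Call the members of $\mathscr P$ of width $d-1$ \emph{hyperplanes}, and let $\mathscr H(S)$ be the set of hyperplanes containing a subset $S$ of $X$.
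The numbers
\[
	\mu_i=\frac{\theta_i^*-\theta_d^*}{\theta_{d-1}^*-\theta_d^*}\quad(0\le i\le d)
\]
are mutually distinct.

\begin{note}\label{count}
If $\partial(x,y)=i$ then $|\mathscr H(\{x,y\})|=\mu_i$.
\end{note}

\begin{proof}
Fix $x$.
The function $y\mapsto|\mathscr H(\{x,y\})|-\mu_{\partial(x,y)}$ lies in $V_1$.
By (UD)$_{d-1}$, it vanishes when $\partial(x,y)\ge d-1$.
By \cite{Tsplit}, no nonzero vector of $V_j$ is supported within distance $r$ of a vertex if $r+j<d$.
Hence the function is zero.
\end{proof}

\begin{note}\label{sections}
Let $Z\in\mathscr P$ have width $j$.
\begin{enumerate}
\item[\textup{(i)}] A hyperplane which contains two vertices of $Z$ at distance $j$ contains $Z$. Thus $|\mathscr H(Z)|=\mu_j$.
\item[\textup{(ii)}] If a hyperplane $C$ meets $Z$ but does not contain it, then $Z\cap C$ is a member of $\mathscr P$ of width $j-1$.
\end{enumerate}
\end{note}

\begin{proof}
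For a fixed $j$, (i) implies (ii).
Indeed, $Z\cap C$ has width at most $j-1$ by (i), and its characteristic vector $\hat Z\circ\hat C$ lies in $V_{d-j+1}$.
Since $w+w^*\ge d$, it is a descendent of width $j-1$.

We prove (i) by downward induction on $j$, the case $j=d$ being trivial.
Let $C$ be a hyperplane and let $x,y\in Z\cap C$ be at distance $j$.
Choose $U\in\mathscr P$ of least width $j'$ subject to $x,y\in U\subseteq C$.
Suppose $j'>j$.
By induction and \eqref{count}, $|\mathscr H(U)|=\mu_{j'}\ne\mu_j=|\mathscr H(\{x,y\})|$.
So some hyperplane $C'$ contains $x,y$ but not $U$.
By (ii) for $j'$, the set $U\cap C'$ contradicts the choice of $U$.
Hence $j'=j$, and $Z=U\subseteq C$ by (UD)$_j$.
\end{proof}

\begin{note}\label{closed}
$\mathscr P$ is closed under nonempty intersections.
\end{note}

\begin{proof}
Let $Z\subsetneq U$ be members of $\mathscr P$.
Their widths differ by (UD), so \eqref{sections}(i) gives a hyperplane containing $Z$ but not $U$.
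Starting from $U=X$ and applying \eqref{sections}(ii) repeatedly, we see that $Z$ is an intersection of hyperplanes.
Hence the intersection of $Z$ with another member $Z'$ arises from $Z'$ by intersecting successively with hyperplanes.
If it is nonempty, it belongs to $\mathscr P$ by \eqref{sections}(ii).
\end{proof}

\begin{note}\label{ratios}
For $0\le i\le d-2$, the ratio $n_i=(\theta_i^*-\theta_{i+1}^*)/(\theta_{i+1}^*-\theta_{i+2}^*)$ is a positive integer.
\end{note}

\begin{proof}
Choose $Z\in\mathscr P$ of width $i+2$ and $x,y\in Z$ at distance $i$.
The set $\mathscr H(\{x,y\})\setminus\mathscr H(Z)$ has $\mu_i-\mu_{i+2}$ elements, and in particular is nonempty.
Send each of its elements $C$ to $U=Z\cap C$, a member of $\mathscr P$ of width $i+1$.
By \eqref{sections}(ii) and (UD)$_{i+1}$, the fiber over $U$ is $\mathscr H(U)\setminus\mathscr H(Z)$, which has $\mu_{i+1}-\mu_{i+2}$ elements.
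So the number of fibers is $n_i+1$.
Since $n_i\ne0$, the result follows.
\end{proof}

\begin{thm}\label{semilattice}
Suppose that $d\ge4$ and that $\mathscr P$ is as in \eqref{family}.
Then the ordering is classical, and $\Gamma$ is a Johnson, Hamming, Grassmann, bilinear forms or dual polar graph.
In particular, this holds if $d\ge4$ and the set of all descendents satisfies \textup{(UD)}$_i$ for all $i$.
\end{thm}

\begin{proof}
The quantity $(\theta^*_{i-1}-\theta^*_{i+2})/(\theta^*_i-\theta^*_{i+1})=n_{i-1}+1+n_i^{-1}$ is independent of $i$.
Hence
\[
	n_{i-1}-n_i=n_{i+1}^{-1}-n_i^{-1}\quad(1\le i\le d-3).
\]
By \eqref{ratios}, the left side is an integer and the right side has absolute value less than $1$.
So both vanish, and since $d\ge4$, all the $n_i$ are equal.
Thus the differences $\theta_i^*-\theta_{i+1}^*$ form a geometric progression, and the ordering is classical.
Now apply \eqref{closed} and \eqref{Tanaka semilattice}.
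\end{proof}

Finally, we show that \eqref{family} does not force a classical ordering when $d=3$.
The example uses Kantor's symmetric designs arising from line ovals \cite{Kantor}.

\begin{exam}
Let $m\ge4$ be a power of $2$.
Let $\mathcal O$ consist of the lines $\zeta=a\xi+a^2$ $(a\in\mathbb{F}_m)$ and $\xi=0$ of the affine plane $\mathbb{F}_m^2$.
There is one line of $\mathcal O$ in each direction, and every point lies on $0$ or $2$ of them.
Their union $\mathcal D$ is an $(m^2,m(m+1)/2,m(m+2)/4)$ difference set.
Let $\Gamma$ have vertices $x^+,x^-$ $(x\in\mathbb{F}_m^2)$, with $x^+$ adjacent to $y^-$ when $x+y\in\mathcal D$.
As the incidence graph of a symmetric design, $\Gamma$ is distance-regular with $d=3$, and it is $Q$-polynomial for the ordering $k,m/2,-m/2,-k$ of its eigenvalues, where $k=|\mathcal D|$.

For a line $L$, let $\ell\in\mathcal O$ be the line with the same direction, and put $Y_L=L^+\cup(L+\ell)^-$.
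Then $Y_L$ induces $K_{m,m}$, and every other vertex has $m/2$ neighbors in $Y_L$.
So $\hat Y_L\in V_1$, and $Y_L$ is a descendent of width $2$.
The edges are descendents of width $1$.
Two distinct sets $Y_L$ are disjoint or meet in an edge, and two vertices at distance $2$ lie in exactly one $Y_L$.
Hence the singletons, the edges, the sets $Y_L$ and $X$ form a family which satisfies (UD)$_i$ for all $i$ and is closed under nonempty intersections.
However, $c_2=m(m+2)/4>m$, so $Y_L$ is not convex.
By \eqref{Tanaka}(i), the ordering is not classical.
\end{exam}

\end{document}
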